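\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newenvironment{remark}{\begin{trivlist}\item[\hskip\labelsep{\bfseries Remark:}]}{\end{trivlist}}
\newenvironment{proof}[1][Proof]{\begin{trivlist}\item[\hskip\labelsep{\bfseries #1:}]}{\hfill$\Box$\end{trivlist}}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\s}{\sigma}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\begin{document}
\title{Block-Spin Transforms of Ising Models:\\
Constrained systems and Gibbs properties\\ at the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether a real-space renormalization map, applied to the Ising model on $\Z^d$ at its critical point, produces a Hamiltonian. To our knowledge this had been proved only in two planar examples. We answer the question positively in every dimension $d\ge2$, for decimation with any spacing and any amount of noise, and for the Kadanoff transformation with any block size and small parameter. The paper has three parts.
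(1) A comparison theorem bounds the influence of one spin on another in the constrained first-layer model, uniformly in the conditioning, by the two-point function of a ferromagnet with strictly reduced couplings. The constrained model need not be ferromagnetic.
(2) It follows that the constrained models are strongly mixing up to and slightly beyond the critical inverse temperature $\beta_c$.
(3) In this range the renormalized interaction exists, decays exponentially, and depends smoothly on temperature and field.
As applications we show that all iterates of decimation exist at $\beta_c$, and that every non-zero i.i.d.\ random field strictly lowers the critical temperature.
\end{abstract}

\section{Introduction}

The renormalization group explains critical singularities by the iteration of a map which is itself supposed to be regular. Short-distance variables are summed out, and the remaining ones are assumed to be governed by a new Hamiltonian that depends smoothly on the old one. This assumption matters most at the critical point.

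It was questioned by Griffiths and Pearce \cite{GP} and by Israel \cite{Is}, who justified it at large field or high temperature and pointed out obstructions elsewhere. Van Enter, Fern\'andez and Sokal \cite{EFS} proved that, at low temperature, decimation and Kadanoff transformations send the Ising model to measures which are not Gibbs for any absolutely summable interaction. Whether these pathologies extend to the critical point was left open. No general principle excludes this: for Potts models with many states they occur even above the transition temperature \cite{EFK}.

Positive results are of two kinds. When the original model is strongly mixing, transformations on a large enough scale behave well, as shown by Martinelli and Olivieri for decimation \cite{MO} and by Bertini, Cirillo and Olivieri for block averages \cite{BCO}. That hypothesis fails at $\beta_c$. The closest result to ours is due to Haller and Kennedy \cite{HK}. With the help of a computer they treated two planar cases: decimation with spacing $2$ for $\beta<1.36\beta_c$, and the Kadanoff transformation on the triangular lattice in a parameter region that reaches beyond $\beta_c$. We know of no earlier result at the critical point in three or more dimensions.

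Our starting point is the two-layer method, in the form given to it by K\"ulske and Opoku \cite{KO}. One freezes the image spins and studies the original spins under this constraint. If the resulting \emph{constrained first-layer model} is stable uniformly in the conditioning, then the image is Gibbs, and continuity estimates for its conditional probabilities follow. In \cite{KO}, which deals with mean-field systems, stability comes from a contraction whose constant is the strength of the interaction times the spread of a spin given its image. The observation is thus what makes the system contract. We use the same mechanism where that product is not small. The interaction is critical and the observation may be arbitrarily weak, so we measure the gain due to the observation against the critical ferromagnet itself.

The tool for this comes from Ding, Song and Sun \cite{DSS}. They proved that in a ferromagnet the influence of a boundary condition is largest when all fields vanish. For noiseless decimation their inequality, together with strict monotonicity of critical points, already suffices. For the other transformations two difficulties remain. A noisy observation only adds fields, and one has to show that these give a \emph{strict} gain. A Kadanoff kernel also adds antiferromagnetic many-body interactions, which destroy the correlation inequalities. We overcome both by a rigidity statement: if the inequality is almost an equality, then locally the system looks like the zero-field ferromagnet. In that case first-order perturbation theory applies and has the right sign. Otherwise the inequality has enough room to absorb the perturbation.

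In Section \ref{s2} we define the transformations and state the main result, Theorem \ref{main}. In Section \ref{s3} we reduce it to a mixing property of the constrained models. This property is proved in Section \ref{s4}, by means of the comparison Theorem \ref{comp}. Section \ref{s5} contains examples, and the Appendix contains the proofs of rigidity and of a monotonicity lemma. We do not treat Kadanoff kernels with large parameter, the majority rule, or iterates of the Kadanoff map.

\section{Generalities on Renormalized Ising Models}\label{s2}
\subsection{Set-up}
Let $d\ge2$. For an edge $e=vw$ write $\s_e=\s_v\s_w$, and for a finite set $B$ write $\s(B)=\sum_{v\in B}\s_v$. The Ising model on $\Z^d$ has the formal Hamiltonian
\[
-H(\s)=\beta\sum_e\s_e+h\sum_v\s_v,\qquad \s_v=\pm1,\quad \beta\ge0,
\]
where $e$ runs over nearest-neighbor edges. Its critical inverse temperature is $\beta_c\ge1/(2d)$. Distances are taken in the maximum norm, and $\s^v$ is $\s$ with the spin at $v$ reversed. For a translation-invariant interaction $\Psi=(\Psi_X)$ we put
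\[
\|\Psi\|_\gamma=\sum_{X\ni0}e^{\gamma\operatorname{diam}X}\|\Psi_X\|_\infty .
\]
The norm $\|\cdot\|_0$ defines the Banach space of absolutely summable interactions.

\subsection{Transforms of the Ising model}
Fix a spacing $b$ and let $B_i=bi+\{0,\dots,b-1\}^d$ for $i\in\Z^d$. Given $\s$, the image spins $\eta_i=\pm1$ are drawn independently with probabilities $T(\eta_i|\s)$. The \emph{Kadanoff transformation} is given by
\begin{equation}\label{kad}
T(\eta_i|\s)=\frac{\exp\bigl(p\,\eta_i\,\s(B_i)\bigr)}{2\cosh\bigl(p\,\s(B_i)\bigr)},\qquad b\ge2,\quad 0<p<\infty,
\end{equation}
and \emph{decimation with noise} by
\begin{equation}\label{dec}
T(\eta_i|\s)=\tfrac12\bigl(1+\eta_i\,\s_{bi}\tanh p\bigr),\qquad b\ge1,\quad 0<p\le\infty .
\end{equation}
The case $p=\infty$, in which we assume $b\ge2$, is ordinary decimation.

\begin{defn}
A transformation is \emph{regular} on a set $\mathcal R$ of parameters $(\beta,h)$ if there are $\gamma>0$ and translation-invariant interactions $\Psi^{\beta,h}$, $(\beta,h)\in\mathcal R$, such that
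\begin{enumerate}
\item $\|\Psi^{\beta,h}\|_\gamma<\infty$;
\item the image of every Ising Gibbs measure at $(\beta,h)$ is a Gibbs measure for $\Psi^{\beta,h}$;
\item the map $(\beta,h)\mapsto\Psi^{\beta,h}$ is $C^\infty$ in the interior of $\mathcal R$, for the norm $\|\cdot\|_0$.
\end{enumerate}
\end{defn}

\begin{thm}\label{main}
Let $d\ge2$.

I) For every $b\ge2$ there are $p_0,c>0$ such that, for $0<p\le p_0$, the Kadanoff transformation \eqref{kad} is regular on $\{\beta\le\beta_c+cp^2,\ h\in\R\}$.

II) For all $b$ and $p$ as in \eqref{dec} there is $\delta>0$ such that decimation with noise is regular on $\{\beta\le\beta_c+\delta,\ |h|\le p/2\}$. For ordinary decimation $h$ is arbitrary.
\end{thm}

\begin{remark}
\textbf{1.} Both regions contain a neighborhood of $(\beta_c,0)$, and hence a piece of the coexistence line. There the plus and minus phases are mapped to Gibbs measures of one and the same interaction.\\
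\textbf{2.} Some upper bound on $\beta$ is necessary, by \cite{EFS}.
\end{remark}

\subsection{Some facts about ferromagnets}
A \emph{ferromagnet} is an Ising model on a finite graph with couplings $J_e\ge0$ and real fields. We use the following standard facts.
\begin{itemize}
\item Increasing functions are positively correlated (FKG). If all fields are non-negative, products of spins have non-negative expectations and covariances (Griffiths).
\item In zero field, if $x\in U$ and $v\notin U$, then $\langle\s_x\s_v\rangle\le\sum_{u\in U,\,u'\notin U}J_{uu'}\langle\s_x\s_u\rangle_U$, where $\langle\cdot\rangle_U$ is the model restricted to $U$. This is a weak form of the Simon--Lieb inequality \cite{Li}.
\item In zero field, moving a bounded number of couplings within a compact subset of $(0,\infty)$ changes all two-point functions by a bounded factor. Indeed, it changes the random-cluster measure by a bounded density.
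\item On $\Z^d$, in zero field and for $\beta<\beta_c$, the two-point function decays exponentially \cite{ABF}.
\end{itemize}
We also use duplicated variables. Let $\s,\s'$ be independent samples and $D=\{v:\s_v\ne\s'_v\}$. Given $D$, the restrictions of $\s$ to $D$ and to $D^c$ are independent ferromagnets with doubled couplings and doubled fields on $D^c$, and with no fields on $D$.

\begin{lem}\label{ferro}
The following hold in a ferromagnet.

(a) $\Cov(\s_u,\s_w)\ge\Cov(\s_u,\s_v)\Cov(\s_v,\s_w)$.

(b) If $J_{vw}>0$, then $\Cov(\s_v,\s_w)$ is bounded below by a positive number that depends only on $J_{vw}$ and on upper bounds for the absolute fields and the sums of the couplings at $v$ and $w$.

(c) If the fields are changed by amounts of total absolute value $A$, then $\Cov(\s_v,\s_w)$ changes by a factor of at most $e^{4A}$.
\end{lem}
\begin{proof}
Condition on a set of spins and apply the law of total covariance. Both of its terms are non-negative, by FKG. For (a), condition on $\s_v$ and keep the covariance of the conditional means. For (b), condition on all spins except $\s_v,\s_w$ and keep the other term. For (c), note that
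\[
\Cov(\s_v,\s_w)=2\,\E\bigl[1_{v,w\in D}\,\E(\s_v\s_w\mid D)\bigr].
\]
The integrand is non-negative and does not depend on the fields, while the law of $D$ changes by a density between $e^{-4A}$ and $e^{4A}$.
\end{proof}

\section{Two-layer Models and Gibbsianness of Renormalized Systems}\label{s3}
Freezing the image spins $\eta$ leads to the constrained first-layer model, with formal weight $e^{-H(\s)}\prod_iT(\eta_i|\s)$. Its Hamiltonian has the form
\begin{equation}\label{cflm}
-H_g(\s)=\beta\sum_e\s_e+\sum_vg_v\s_v+\sum_iW(\s_{B_i}),
\end{equation}
and we distinguish two cases.
\begin{itemize}
\item[(K)] $W(\s_B)=-\log\cosh(p\,\s(B))+p^2|B|/2$, and the fields $g_v$ are arbitrary.
\item[(F)] $W=0$, and $|g_v|\ge\lambda>0$ for all $v\in b\Z^d$.
\end{itemize}
The Kadanoff kernel gives case (K), with $g_v=h+p\eta_i$ on $B_i$. Decimation with $p<\infty$ and $|h|\le p/2$ gives case (F), with $g_{bi}=h+p\eta_i$ and $\lambda=p/2$. For $p=\infty$ the spins on $b\Z^d$ are part of the boundary condition. Their fields then play no role, and we set them equal to $\lambda=1$.

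Let $\mu^\tau_\Lambda$ be the Gibbs distribution of \eqref{cflm} in a finite set $\Lambda$, with boundary condition $\tau$.

\begin{thm}\label{mix}
In case (K) there are $p_0,c>0$, depending on $d,b$, for which the following holds with $0<p\le p_0$ and $\delta=cp^2$. In case (F) it holds with some $\delta=\delta(d,b,\lambda)>0$.

There are $C,\gamma>0$ such that, for all $\beta\le\beta_c+\delta$, all fields $g$ allowed in the respective case, all finite $\Lambda$ and all $\tau$,
\begin{equation}\label{ssm}
\bigl|\mu^\tau_\Lambda(\s_x)-\mu^{\tau^y}_\Lambda(\s_x)\bigr|\le Ce^{-\gamma|x-y|},\qquad x\in\Lambda,\ y\notin\Lambda .
\end{equation}
\end{thm}

\begin{remark}
There is no restriction on the shape of $\Lambda$, so \eqref{ssm} survives conditioning on further spins. Change the boundary spins one at a time and couple the spins of a set $A\subset\Lambda$ one at a time. For $f$ depending on $\s_A$ this gives
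\begin{equation}\label{ssm2}
|\mu^\tau_\Lambda(f)-\mu^{\tau'}_\Lambda(f)|\le C\|f\|_\infty\sum_{x\in A}\ \sum_{y:\,\tau_y\ne\tau'_y}e^{-\gamma|x-y|}.
\end{equation}
In particular, covariances of local functions decay exponentially.
\end{remark}

We prove Theorem \ref{mix} in Section \ref{s4}. The passage from it to the main theorem follows familiar lines \cite{EFS,HK,KO}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Lambda$ be a finite union of blocks and let $Z^\tau_\Lambda(\eta)$ be the constrained partition function. If $B_i$ and its neighbors lie in $\Lambda$, the ratio $Z^\tau_\Lambda(\eta^i)/Z^\tau_\Lambda(\eta)$ is the constrained expectation of a positive local function. This function is $\exp(-2p\eta_i\s(B_i))$ for \eqref{kad}, it is $\exp(-2p\eta_i\s_{bi})$ for \eqref{dec} with $p<\infty$, and it is $\exp(-2\eta_i(h+\beta\sum_{v\sim bi}\s_v))$ for $p=\infty$. By \eqref{ssm2} the limit
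\[
E_i(\eta)=\lim_{\Lambda\uparrow\Z^d}\log\frac{Z^\tau_\Lambda(\eta^i)}{Z^\tau_\Lambda(\eta)}
\]
exists uniformly in $\eta$ and $\tau$, and does not depend on $\tau$. Reversing $\eta_j$ changes the constrained model only in $B_j$. Conditioning on $\s_{B_j}$ and using \eqref{ssm2} again, we get the continuity estimate
\begin{equation}\label{cont}
|E_i(\eta)-E_i(\eta^j)|\le Ce^{-\gamma|i-j|}.
\end{equation}

Take any Ising Gibbs measure and form the joint law of $(\s,\eta)$. By the DLR equations, the probability of $\eta_i$ given the other image spins and $\s_{\Lambda^c}=\tau$ is $(1+Z^\tau_\Lambda(\eta^i)/Z^\tau_\Lambda(\eta))^{-1}$. By uniform convergence, its probability given only the other image spins is $(1+e^{E_i(\eta)})^{-1}$.

We now construct the interaction by Kozlov's telescoping \cite{Ko}. Let $\preceq$ be the lexicographic order and $X_{i,r}=\{j\preceq i:|j-i|\le r\}$. Let $\eta[X]$ equal $\eta$ on $X$ and $+1$ elsewhere. Put $U_i(\eta)=1_{\eta_i=-1}E_i(\eta)$ and
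\[
\Psi_{X_{i,0}}(\eta)=U_i(\eta[X_{i,0}]),\qquad
\Psi_{X_{i,r}}(\eta)=U_i(\eta[X_{i,r}])-U_i(\eta[X_{i,r-1}])\quad(r\ge1).
\]
All other $\Psi_X$ are zero. By \eqref{cont}, $\|\Psi\|_{\gamma'}<\infty$ for $\gamma'<\gamma/2$. If $\eta$ has finitely many minus spins, then $\sum_X\Psi_X(\eta)$ telescopes to $\lim_\Lambda\log(Z^\tau_\Lambda(+)/Z^\tau_\Lambda(\eta))$. Hence
\[
\sum_{X\ni i}\bigl(\Psi_X(\eta)-\Psi_X(\eta^i)\bigr)=E_i(\eta)
\]
for such $\eta$, and by continuity for all $\eta$. The image measure therefore has the single-site conditional probabilities of $\Psi$. These are positive, so it is a Gibbs measure for $\Psi$ \cite[Theorem 1.33]{Ge}.

It remains to prove smoothness. A derivative of order $n\ge1$ of $\log Z^\tau_\Lambda(\eta)$ in $(\beta,h)$ is a sum of joint cumulants of $n$ observables $\s_e$ or $\s_v$. Take the double difference of one such cumulant in $\eta_i$ and $\eta_j$. If the $n$ observables and the two blocks span a set of diameter $R$, they split into two groups separated by a distance of at least $R/(n+1)-O(1)$. If both groups contain observables, the cumulant is exponentially small in that distance. If not, one of the two blocks is far from all the observables, and the corresponding difference is exponentially small by \eqref{ssm2}. Summing over the positions of the observables, we find that the derivatives of order $n$ of the finite-volume version of $\Psi_{X_{i,r}}$ are bounded by $C_ne^{-\gamma_nr}$, with $\gamma_n>0$. The case $r=0$ is the same with a single difference. These bounds are uniform in $\Lambda$ and locally uniform in $(\beta,h)$, so they pass to the limit and imply the third property.
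\end{proof}

\section{Mixing of constrained systems and the comparison theorem}\label{s4}
Put $\beta_0=1/(8d)$. For $\beta\le\beta_0$, and $p$ small in case (K), Dobrushin's uniqueness condition holds uniformly in the fields and gives \eqref{ssm}. So we assume from now on that $\beta\in[\beta_0,2\beta_c]$.

We tile $\Z^d$ with cubes of side $\ell$, called \emph{cells}. In case (K) the cells are the blocks, so $\ell=b$. In case (F) we take $\ell=4b$. A site is \emph{interior} if all its neighbors lie in its own cell. In case (F) every cell has at least two interior sites in $b\Z^d$. Throughout this section, positive constants $c,C$ depend only on $d$ and $\ell$ unless stated otherwise.

The only properties of $W$ that we need in case (K) are that it is even and that
\begin{equation}\label{Wexp}
W(\s_B)=-p^2\sum_{\{v,w\}\subset B}\s_v\s_w+O(p^4),
\end{equation}
where the sum is over unordered pairs of distinct sites.

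\subsection{Comparison systems}
Fix a box made of cells. In the middle of every edge of the box that joins two different cells we insert a \emph{link spin}. It is coupled to both endpoints with strength $\beta'$, where $\tanh^2\beta'=\tanh\beta$. If the link spins carry no field, summing over them restores the original model. Link spins belong to no cell. Call the resulting graph $\mathbb G$ and put $\bar J=\max\{2\beta,\beta'\}$.

\begin{defn}\label{system}
A \emph{system} consists of the following data.
\begin{enumerate}
\item A set $V$ of vertices of $\mathbb G$ and a family of cells contained in $V$, called \emph{active}.
\item Couplings $J_e$ on the edges inside $V$. They equal $\beta'$ at link spins and $\beta$ in active cells, and they lie in $[\beta/2,2\beta]$ in the other cells.
\item Real \emph{fields} $g_v$ and \emph{sources} $s_v,\bar s_v$ for $v\in V$, with $|s_v|\le\bar s_v\le\bar Jn_v$. Here $n_v$ is the number of neighbors of $v$ in $\mathbb G$ that are not in $V$.
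\end{enumerate}
In case (F) we also require every active cell to have two interior sites with $|g_v|\ge\lambda$.
\end{defn}

Given $\kappa\in(0,\beta_0/2]$, a system defines three probability measures on $\{\pm1\}^V$:
\begin{align*}
\mu^\pm&\propto\exp\Bigl(\sum_eJ_e\s_e+\sum_{B\text{ active}}W(\s_B)+\sum_v(g_v\pm s_v)\s_v\Bigr),\\
\mu^0&\propto\exp\Bigl(\sum_eJ_e\s_e-\kappa\sum_{B\text{ active}}\ \sum_{e\subset B}\s_e+\sum_v\bar s_v\s_v\Bigr).
\end{align*}
Thus $\mu^0$ is a ferromagnet with non-negative fields, and it contains neither $g$ nor $W$. We set
\[
\Delta_x=\tfrac12\bigl(\mu^+(\s_x)-\mu^-(\s_x)\bigr),\qquad F_x=\mu^0(\s_x).
\]
To \emph{pin} a vertex $v$ is to condition $\mu^+$ and $\mu^0$ on $\s_v=+1$, and $\mu^-$ on $\s_v=-1$. We write $\Delta^v_x$ and $F^v_x$ for the resulting quantities. If $v$ is not in an active cell, pinning gives a system on $V\setminus\{v\}$, in which $s_w$ and $\bar s_w$ have increased by $J_{vw}$.

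\begin{thm}\label{comp}
In case (K) let $p\le p_0(d,b)$ and $\kappa=cp^2$, with $p_0$ and $c$ small enough. In case (F) let $\kappa=\kappa(d,\ell,\lambda)>0$ be small enough. Then every system satisfies
\begin{equation}\label{claim}
|\Delta_x|\le F_x\qquad(x\in V),
\end{equation}
and also $|\Delta^y_x|\le F^y_x$ for all $x,y\in V$.
\end{thm}

\begin{remark}
Without active cells this is, in essence, the inequality of Ding, Song and Sun \cite{DSS}. The induction over vertices and sources used below is modeled on theirs. What is new is the treatment of active cells, which yields $\kappa>0$ and allows for $W$.
\end{remark}

We denote by $(H_n)$ the statement that \eqref{claim} holds for all systems with at most $n$ active cells. The statement $(H_{-1})$ is empty.

\subsection{Removing a source}
\begin{lem}\label{step}
Consider a system, a vertex $v\in V$ and $t>0$ with $|s_v-t|\le\bar s_v-t$. Assume \eqref{claim} for all systems obtained by lowering $s_v$ and $\bar s_v$ by $t$ and giving $g_v$ an arbitrary value. Write
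\[
\mu^\pm(\s_v)=\tanh(u\pm a),\qquad\mu^0(\s_v)=\tanh a_0,\qquad\theta_0=\frac{1-e^{-2t}}{1+e^{-2a_0}} .
\]
Then $a\le a_0$, and there is a number $\theta$ with
\begin{equation}\label{theta}
(1-e^{-2t})\min_\pm\mu^\pm(\s_v=\pm1)\le\theta\le\frac{1-e^{-2t}}{1+e^{-2a}\cosh2u}\le\theta_0
\end{equation}
such that, for all $x\in V$ and $\iota=\pm1$,
\begin{equation}\label{key}
F_x-\iota\Delta_x\ \ge\ \theta\,(F^v_x-\iota\Delta^v_x)+\tfrac12(\theta_0-\theta)\Cov_{\mu^0}(\s_x,\s_v).
\end{equation}
\end{lem}
\begin{proof}
Since $\bar s_v>0$, the vertex $v$ is not an interior site of an active cell. So every value of $g_v$ is allowed. Lower the sources by $t$ and replace $g_v$ by $g_v-u$. Then \eqref{claim} at $v$ gives $\tanh(a-t)\le\tanh(a_0-t)$, so $a\le a_0$.

Put $\alpha_\pm=\mu^\pm(\s_v=\pm1)$, and let $\theta\in(0,\min\alpha_\pm)$ be the solution of
\[
(1-\theta/\alpha_+)(1-\theta/\alpha_-)=e^{-4t}.
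\]
The first bound in \eqref{theta} is immediate. The second follows from the arithmetic-geometric mean inequality and $\frac12(\alpha_+^{-1}+\alpha_-^{-1})=1+e^{-2a}\cosh2u$. The third follows from $a\le a_0$.

Define probability measures $\tilde\mu^\pm$ and $\tilde\mu^0$ by
\[
\mu^\pm=\theta\,\mu^\pm(\,\cdot\,|\s_v=\pm1)+(1-\theta)\tilde\mu^\pm,\qquad
\mu^0=\theta_0\,\mu^0(\,\cdot\,|\s_v=+1)+(1-\theta_0)\tilde\mu^0 .
\]
The measure $\tilde\mu^\pm$ is $\mu^\pm$ with the extra field $\pm\frac12\log(1-\theta/\alpha_\pm)$ at $v$. By the choice of $\theta$, these two fields are $\zeta\mp t$ for some $\zeta\in\R$. Likewise $\tilde\mu^0$ is $\mu^0$ with the extra field $-t$. So the three measures belong to one of the systems in the hypothesis, and $|\tilde\Delta_x|\le\tilde F_x$. Now
\[
F_x-\iota\Delta_x=\theta(F_x^v-\iota\Delta_x^v)+(1-\theta)(\tilde F_x-\iota\tilde\Delta_x)+(\theta_0-\theta)(F^v_x-\tilde F_x).
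\]
Finally $F^v_x-F_x=\Cov_{\mu^0}(\s_x,\s_v)/(1+F_v)\ge0$ and $F_x^v-\tilde F_x=(F^v_x-F_x)/(1-\theta_0)$. This proves \eqref{key}.
\end{proof}

\subsection{Entering an active cell}\label{enter}
Let $\cS$ be a system with $n$ active cells. Let $B$ be one of them, $y\in B$, and $x\in V\setminus\{y\}$. Let $\cT$ be the system obtained by declaring $B$ inactive, with couplings $\beta$, and then pinning $y$. It has $n-1$ active cells. Denote its measures by $\nu^\pm,\nu^0$, where we regard $\s_y$ as fixed at its pinned value, and its quantities at $x$ by $\Delta$ and $F$.

For configurations $\tau\in\{\pm1\}^B$ with $\tau_y=+1$ put
\begin{gather*}
\Phi(\tau)=\nu^0(\s_x\,|\,\s_B=\tau),\qquad\omega=\max\Phi-\min\Phi,\\
\rho=\max_{\pm}\max_\tau\bigl|\nu^\pm(\s_B=\pm\tau)-\nu^0(\s_B=\tau)\bigr| .
\end{gather*}
The function $\Phi$ is increasing and does not depend on the couplings inside $B$. The number $\omega$ measures how much the cell matters for $x$. It can be arbitrarily small, so all errors must be bounded relative to it. The number $\rho$ measures how far $\nu^\pm$ are from the comparison ferromagnet inside $B$. Since couplings and sources are bounded, $\nu^0$ gives probability at least $c$ to each configuration on $B\setminus\{y\}$ and the adjacent link spins.

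\begin{lem}\label{exit}
There is a site $z\in B\setminus\{y\}$ with the following property. If $y\in U\subset B$, and $v$ equals $z$ or is joined to $z$ by a path, within $B\setminus U$, then
\[
\Cov_{\nu^0(\cdot|\s_U=+)}(\s_x,\s_v)\ge c\,\omega .
\]
\end{lem}
\begin{proof}
Some increment of $\Phi$, in a coordinate $z$ say, is at least $\omega/|B|$. Up to a bounded factor, this increment is the covariance of $\s_x$ and $\s_z$ given the other spins of $B$. Changing those spins changes a bounded number of fields by bounded amounts. By Lemma \ref{ferro}(c), all increments of $\Phi$ in the coordinate $z$ are therefore at least $2c\omega$. So $\Phi-c\omega\s_z$ is increasing. Under $\nu^0(\cdot|\s_U=+)$, FKG gives
\[
\Cov(\s_x,\s_v)=\Cov(\Phi,\s_v)\ge c\omega\Cov(\s_z,\s_v).
\]
The last covariance is bounded below by Lemma \ref{ferro}(a) and (b).
\end{proof}

The next statement is the heart of the argument.

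\begin{prop}[Rigidity]\label{rigid}
For every $\rho_0>0$ there is $r>0$, depending only on $d,\ell$ and $\rho_0$, such that the following holds. If $(H_{n-1})$ is true and $\rho\ge\rho_0$, then
\[
|\Delta|\le F-r\omega .
\]
\end{prop}
Note that $r$ does not depend on $p$ or $\kappa$. The proof is given in the Appendix.

\begin{prop}\label{cell}
The constants in Theorem \ref{comp} can be chosen, independently of $n$, so that $(H_{n-1})$ implies $|\Delta^y_x|\le F^y_x$ for the system $\cS$.
\end{prop}
\begin{proof}
The measure $\mu^0(\cdot|\s_y=+1)$ is $\nu^0$ with the couplings in $B$ lowered by $\kappa$. Both quantities $F^y_x$ and $F$ are averages of $\Phi$, so
\begin{equation}\label{cost}
F^y_x\ge F-C\kappa\,\omega .
\end{equation}

\emph{Case (F).} Here $\Delta^y_x=\Delta$. There is an interior site $k\ne y$ of $B$ with $|g_k|\ge\lambda$, and it has no source in $\cS$. Given the other spins of $B$, the laws of $\s_k$ under $\nu^+$ and $\nu^0$ differ exactly by the field $g_k$. Hence $\rho\ge\rho_0$ for some $\rho_0=\rho_0(d,\ell,\lambda)>0$. Proposition \ref{rigid} and \eqref{cost} give the claim if $\kappa\le r/C$.

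\emph{Case (K).} Write $\varepsilon=p^2$. The pinned measures of $\cS$ are $\hat\nu^\pm\propto e^W\nu^\pm$, where $W=W(\s_B)$. Let also $\hat\nu^0\propto e^W\nu^0$ and $\hat F=\hat\nu^0(\s_x)$.

We first estimate $\hat F$. All covariances $\Cov_{\nu^0}(\s_x,\s_v\s_w)$ are non-negative by Griffiths' inequality. The one with $\{v,w\}=\{y,z\}$ is at least $c\omega$ by Lemma \ref{exit}. So \eqref{Wexp} gives, for small $\varepsilon$ and some $c_1=c_1(d,\ell)>0$,
\begin{equation}\label{gain}
\hat F=F+\frac{\Cov_{\nu^0}(\Phi,e^W)}{\nu^0(e^W)}\le F-c_1\varepsilon\,\omega .
\end{equation}

Next we write $e^W$ as a mixture of ferromagnetic weights. For each choice $\xi$ of signs $\xi_e=\pm1$ on the edges of $B$, let
\[
f_\xi=\exp\Bigl(\frac\beta2\sum_{e\subset B}\xi_e\s_e\Bigr).
\]
These functions span all products of the $\s_e$. Since $B$ is connected, they span all even functions of $\s_B$. Moreover $\sum_\xi f_\xi$ is a positive constant. Expand the bounded even function $(e^W-1)/\varepsilon$ in the $f_\xi$, and add a large multiple of $\sum_\xi f_\xi$. This gives
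\[
e^W=(1-A\varepsilon)+\varepsilon\sum_\xi q_\xi f_\xi,\qquad0\le A\le C,\quad0\le q_\xi\le C .
\]
Use the extra index $\xi=*$ for the constant term. We obtain convex decompositions
\[
\hat\nu^\pm=\sum_\xi\pi^\pm_\xi\nu^\pm_\xi,\qquad\hat\nu^0=\sum_\xi\pi^0_\xi\nu^0_\xi .
\]
For $\xi=*$ the components are the measures of $\cT$. For $\xi\ne*$ they belong to the system with couplings $\beta+\xi_e\beta/2$ in $B$, and $\pi^\pm_\xi=\varepsilon q_\xi\nu^\pm(f_\xi)/\nu^\pm(e^W)$, with the same formula for $\pi^0_\xi$. All these systems have $n-1$ active cells, so their quantities at $x$ satisfy $|\Delta_\xi|\le F_\xi$. Since $W$ and $f_\xi$ are even and $e^W=1+O(\varepsilon)$, we have
\[
|\pi^\pm_\xi-\pi^0_\xi|\le C\varepsilon\rho\qquad\text{for all }\xi,\text{ including }*.
\]

Let $\pi_\xi=\min\{\pi^+_\xi,\pi^-_\xi\}$. Then $\hat\nu^\pm-\sum_\xi\pi_\xi\nu^\pm_\xi$ is a positive measure of mass $1-\sum_\xi\pi_\xi$, and it is a mixture of measures $\nu^\pm(\cdot|\s_B)$. For any configurations $\tau,\tau'$ on $B$ with $\tau_y=-\tau'_y=1$ we have
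\[
\tfrac12\bigl|\nu^+(\s_x|\s_B=\tau)-\nu^-(\s_x|\s_B=\tau')\bigr|\le\max\Phi .
\]
This is trivial if $x\in B$. Otherwise it is $(H_{n-1})$ for the system on $V\setminus B$ in which a link spin attached to $v\in B$ receives the field $\beta'(\tau_v+\tau'_v)/2$, the source $s=\beta'(\tau_v-\tau'_v)/2$, and $\bar s=\beta'$. Therefore
\[
|\Delta^y_x|\le\sum_\xi\pi_\xi F_\xi-\pi_*(F-|\Delta|)+\Bigl(1-\sum_\xi\pi_\xi\Bigr)\max\Phi .
\]
Subtract $\hat F=\sum_\xi\pi_\xi^0F_\xi$. Since $0\le\max\Phi-F_\xi\le\omega$, and $\pi_*\ge1/2$ for small $\varepsilon$, we find
\begin{align*}
|\Delta^y_x|-\hat F&\le-\pi_*(F-|\Delta|)+\sum_\xi(\pi^0_\xi-\pi_\xi)(\max\Phi-F_\xi)\\
&\le-\tfrac12(F-|\Delta|)+C_1\varepsilon\rho\,\omega .
\end{align*}
Take $\rho_0=c_1/(2C_1)$, and let $r$ be given by Proposition \ref{rigid}. If $\rho<\rho_0$, the right side is at most $c_1\varepsilon\omega/2$. If $\rho\ge\rho_0$, it is at most $(C_1\varepsilon-r/2)\omega$, which is non-positive for small $\varepsilon$. In both cases \eqref{gain} yields
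\[
|\Delta^y_x|\le F-c_1\varepsilon\,\omega/2 .
\]
By \eqref{cost} it suffices to take $\kappa=c_1\varepsilon/(2C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
Assume $(H_{n-1})$. We prove \eqref{claim} for systems with $n$ active cells by induction on $|V|$ and, for fixed $|V|$, on the number of vertices with $\bar s_v>0$. If there are none, then $\mu^+=\mu^-$ and the claim is clear.

Otherwise choose $v$ with $\bar s_v>0$. Exchanging $\mu^+$ and $\mu^-$ if necessary, we may assume $s_v\ge0$. Lowering $\bar s_v$ to $s_v$ can only decrease $F_x$, so we may assume $\bar s_v=s_v=:t$. If $t=0$ we are done by induction. If $t>0$, the hypothesis of Lemma \ref{step} holds by induction. By \eqref{key} it is then enough to know that $|\Delta^v_x|\le F^v_x$. This is trivial for $x=v$. If $v$ is not in an active cell, it is \eqref{claim} for a system with fewer vertices. If $v$ is in an active cell, it is Proposition \ref{cell}.

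This proves $(H_n)$ for all $n$. The same three cases give the second assertion.
\end{proof}

\subsection{Strict subcriticality of the comparison ferromagnet}
We have to show that a reduction of the couplings inside the cells is worth a reduction of all couplings. This is a statement of the Aizenman--Grimmett type \cite{AG,BGK}. With Section \ref{s5} in mind, we allow the reduction to occur only in a random set of cells.

\begin{lem}\label{mono}
Let $\chi_B\in\{0,1\}$ be independent with $\E\chi_B\ge p_1>0$. Consider the zero-field ferromagnet on a box made of cells, with coupling $\beta-\kappa\chi_B$ inside the cell $B$ and coupling $\beta$ between cells. Let $G(x,y)$ be its two-point function. There is $K=K(d,\ell,p_1)\ge1$ such that, for $|x-y|\ge2$, the mean $\E G(x,y)$ is at most the two-point function of the box with uniform coupling $\beta-\kappa/K$.
\end{lem}
The proof is in the Appendix.

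\begin{proof}[Proof of Theorem \ref{mix}]
Take a box made of cells that contains $y$, the set $\Lambda$, its neighbors, and every cell meeting $\Lambda$. Consider the system on the whole graph $\mathbb G$ in which all cells are active and all sources vanish. Its fields are $g_v$ on $\Lambda\cup\{y\}$, zero on link spins, and $L\tau_v$ at the other sites, with $L\ge\lambda$ in case (F). Apply the second assertion of Theorem \ref{comp} and let $L\to\infty$. We obtain
\begin{equation}\label{final}
\bigl|\mu^\tau_\Lambda(\s_x)-\mu^{\tau^y}_\Lambda(\s_x)\bigr|\le2F^y_x=2G(x,y),
\end{equation}
where $G$ is as in Lemma \ref{mono} with $\chi\equiv1$. Put $\delta=\kappa/(2K)$. For $\beta\le\beta_c+\delta$, that lemma and Griffiths' inequality bound $G(x,y)$ by the two-point function on $\Z^d$ at $\beta_c-\delta$, which decays exponentially.
\end{proof}

\section{Examples}\label{s5}
\subsection{Iterated decimation}
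The $n$-th iterate of ordinary decimation with spacing $b$ is decimation with spacing $b^n$. So Theorem \ref{main} has the following consequence.

\begin{cor}
For $d\ge2$, $b\ge2$, $\beta\le\beta_c$ and any $h$, every iterate of decimation maps the Ising model to a Gibbs measure with an exponentially decaying interaction.
\end{cor}

In Israel's example, $d=b=2$, the exact threshold can be read off from \cite{DSS} alone. The graph $\Z^2\setminus2\Z^2$ is a square lattice with one extra site on each edge. Its critical point is $\beta_*=\frac12\operatorname{arcosh}(1+\sqrt2)\approx1.73\beta_c$. Apply Theorem \ref{comp} without active cells, after removing from $V$ the sites of $2\Z^2$ other than $y$. If $y\in2\Z^2$, use also the Simon--Lieb inequality. This gives \eqref{ssm} for $\Lambda\subset\Z^2\setminus2\Z^2$ and $\beta<\beta_*$, so the decimated measure is Gibbs in this range. For $\beta>\beta_*$ and $h=0$ it is not \cite{EFS}.

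\subsection{Independent spin flips}
If each spin flips at rate one for a time $t$, we obtain \eqref{dec} with $b=1$ and $\tanh p=e^{-2t}$. In zero field, the evolved measure is known to be Gibbs for small $t$ and, at low temperature, to be non-Gibbs for large $t$ \cite{EFHR}. In Theorem \ref{mix}, $\delta$ depends on the fields only through the lower bound $\lambda$. Hence for every $t_0<\infty$ there is $\delta>0$ such that, for $\beta\le\beta_c+\delta$, every zero-field Gibbs measure stays Gibbs during $(0,t_0]$, with an exponentially decaying interaction. The critical measure does so at all times, and the time at which the Gibbs property is first lost diverges as $\beta\downarrow\beta_c$.

\subsection{Random fields}
For the random field Ising model in $d\ge3$ and weak disorder, exponential decay was proved for $\beta<\beta_c$ in \cite{DSS}. For $\beta>\beta_c$, sufficiently weak Gaussian fields leave long-range order intact \cite{DLX}. Our comparison covers the point $\beta_c$ itself and an interval beyond it.

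\begin{cor}
Let $W=0$ and let the fields $g_v$ be i.i.d.\ and not almost surely zero. There are $\delta,C,\gamma>0$ such that, for $\beta\le\beta_c+\delta$,
\[
\E\sup_{\Lambda,\tau}\bigl|\mu^\tau_\Lambda(\s_x)-\mu^{\tau^y}_\Lambda(\s_x)\bigr|\le Ce^{-\gamma|x-y|},
\]
the supremum being over $\Lambda$ containing $x$ but not $y$. In particular, the Gibbs measure is almost surely unique.
\end{cor}
\begin{proof}
Choose $\lambda>0$ such that $|g_0|\ge\lambda$ has positive probability, and take $\ell=4$. Declare a cell active if it has two interior sites with $|g_v|\ge\lambda$, and let $\chi_B$ be the indicator of this event. Then \eqref{final} holds with the random function $G$ of Lemma \ref{mono}, which increases with the box. Monotone convergence and that lemma give the bound, with $\delta=\kappa/(2K)$. Summing it over the boundary of a large box around $x$ shows that the plus and minus states coincide almost surely.
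\end{proof}

\section{Appendix}
\subsection{Proof of Proposition \ref{rigid}}
If $\omega=0$, the claim is $(H_{n-1})$. Suppose that it fails for every $r$. Then there is a sequence of instances of the setting of Section \ref{enter}, each satisfying its hypothesis $(H_{n-1})$, with
\[
\omega>0,\qquad F-|\Delta|=o(\omega),\qquad\rho\ge\rho_0 .
\]
All data, including $\beta,p,\kappa,n$ and the box, may vary along the sequence. Let $M$ be the set of link spins in $V$ that are adjacent to $B$. After translating and passing to a subsequence, we may assume that $B,M,y$ and the site $z$ of Lemma \ref{exit} are fixed. We may also assume that $\beta$ converges, that all conditional laws of the spins in $B\cup M$ converge, and that each $g_v$ with $v\in B\cup M$ either stays bounded or tends to $\pm\infty$. We will show that $\rho\to0$.

For $y\in U\subset B\cup M$, pinning $U\setminus\{y\}$ in $\cT$ gives a system with $n-1$ active cells. Denote its measures by $\nu_U^\pm,\nu_U^0$, covariances under $\nu^0_U$ by $\Cov_U$, and its deficits by
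\[
R^\iota_k(U)=\nu^0_U(\s_k)-\tfrac\iota2\bigl(\nu^+_U(\s_k)-\nu^-_U(\s_k)\bigr)\ge0 .
\]
We say that $v$ is \emph{matched at} $U$ if $\nu^\pm_U(\s_v)\mp\nu^0_U(\s_v)\to0$ for both signs. In that case $R^+_v(U)\to0$. Also $g_v$ is bounded, since $\nu^0_U(\s_v)$ stays away from $\pm1$ and $v$ has bounded couplings and sources.

Let $v\in(B\cup M)\setminus U$ have a neighbor in $U\cap B$, and let $t\ge\beta_0$ be the coupling between them. This neighbor contributes $t$ to both sources at $v$, so Lemma \ref{step} applies. It gives two rules, for any sequence of scales $w>0$.
\begin{itemize}
\item[(R1)] If $R^\iota_k(U)=o(w)$ and $\liminf\Cov_U(\s_k,\s_v)/w>0$, then $v$ is matched at $U$.
\item[(R2)] If $R^\iota_k(U)=o(w)$ and $g_v$ is bounded, then $R^\iota_k(U\cup\{v\})=o(w)$.
\end{itemize}
In the first case \eqref{key} gives $\theta_0-\theta\to0$. Since $a\le a_0$ and $a_0$ is bounded, \eqref{theta} then forces $u\to0$ and $a-a_0\to0$. In the second case $\theta$ is bounded below by \eqref{theta}, and we use \eqref{key} again.

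\medskip\noindent
\textbf{Step 1: the deficit vanishes at every site of the cell.} We claim that
\begin{equation}\label{tight}
R^+_k(B\setminus\{k\})\to0\qquad\text{for all }k\in B\setminus\{y\}.
\end{equation}
A cube of side at least $2$ in dimension at least $2$ is a $2$-connected graph. So there is a self-avoiding path in $B$ from $y$ to $z$ that passes through $k$. By assumption $R^\iota_x(\{y\})=o(\omega)$ for the appropriate sign $\iota$.

Follow the path, with $U$ the part already traversed and $v$ the next site. The rest of the path joins $v$ to $z$, so $\Cov_U(\s_x,\s_v)\ge c\omega$ by Lemma \ref{exit}. By (R1) the site $v$ is matched at $U$. By (R2) we can add it to $U$ and continue. When we reach $k$, we have found a connected set $U_k\subset B\setminus\{k\}$, containing $y$, at which $k$ is matched.

This holds for every $k$, so all fields on $B\setminus\{y\}$ are bounded. The set $B\setminus\{k\}$ is connected. We can therefore enlarge $U_k$ to $B\setminus\{k\}$ one adjacent site at a time. Rule (R2), with target $k$ and $w=1$, gives \eqref{tight}.

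\medskip\noindent
\textbf{Step 2: identification of the environment of $k$.} Fix $k$, put $U_0=B\setminus\{k\}$, and let $M_k\subset M$ consist of the link spins adjacent to $U_0$. Let $P^+$ and $P^0$ be the limit laws of $(\s_k,\s_{M_k})$ under $\nu^+_{U_0}$ and $\nu^0_{U_0}$. Set
\[
N=\{m\in M_k:\Cov_{P^0}(\s_k,\s_m)>0\},\qquad N'=M_k\setminus N .
\]
By Lemma \ref{ferro}(a), under $P^0$ every spin of $N'$ is uncorrelated with every spin of $N\cup\{k\}$. Since $P^0$ satisfies the FKG inequality, $\s_{N'}$ is then independent of $(\s_k,\s_N)$. Indeed, any function of either group becomes increasing when a large multiple of the sum of that group is added to it or to its negative, and this forces all covariances between the groups to vanish.

Once $U_0$ is pinned, each spin of $M_k$ has at most one remaining neighbor. Pinning it, instead of summing over it, only changes the field at that neighbor by a bounded amount. So Lemma \ref{ferro}(c) gives
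\begin{equation}\label{probe}
\liminf\Cov_{U_0\cup Y}(\s_k,\s_m)>0\qquad\text{for }m\in N,\ Y\subset M_k\setminus\{m\}.
\end{equation}
By \eqref{tight} and (R1), each $m\in N$ is matched at $U_0$, so its field is bounded. Let $N''\subset N'$ consist of the spins of $N'$ with bounded field. The remaining spins of $N'$ are deterministic under $P^+$.

By (R2), $R^+_k(U_0\cup Y)\to0$ for every $Y\subset N\cup N''$. By (R1) and \eqref{probe}, the site $k$ and every $m\in N\setminus Y$ are matched at $U_0\cup Y$. Now take $A\subset N\cup\{k\}$ and $Y\subset N''$. Multiplying conditional probabilities one spin at a time, with $k$ last, we get
\[
P^+(\s_A=+\mid\s_Y=+)=P^0(\s_A=+\mid\s_Y=+)=P^0(\s_A=+).
\]
Events of this form determine the law. Hence under $P^+$, too, $(\s_k,\s_N)$ is independent of $\s_{N'}$, and it has the same law as under $P^0$.

\medskip\noindent
\textbf{Step 3: conclusion.} Let $\tau$ be any configuration on $U_0$ with $\tau_y=+1$. The law of $(\s_k,\s_{M_k})$ given $\s_{U_0}=\tau$ arises from its law given $\s_{U_0}=+$ by adding bounded fields at $k$ and on $M_k$. These fields are the same for $\nu^+$ and $\nu^0$, because $B$ is inactive in $\cT$. By Step 2, the two resulting laws of $\s_k$ have the same limit:
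\[
\nu^+(\s_k\mid\s_{U_0}=\tau)-\nu^0(\s_k\mid\s_{U_0}=\tau)\to0 .
\]
This holds for all $k\in B\setminus\{y\}$ and all $\tau$. The law of $\s_{B\setminus\{y\}}$ under $\nu^0$ is uniformly positive, and a positive law is determined continuously by its single-site conditional probabilities. So the laws of $\s_B$ under $\nu^+$ and $\nu^0$ have the same limit. Steps 2 and 3 apply equally to $\nu^-$ with all spins reversed. Thus $\rho\to0$, a contradiction.\hfill$\Box$

\subsection{Proof of Lemma \ref{mono}}
All couplings below lie in $[\beta_0/2,2\beta_c]$. Write $G=G(x,y)$ and $\partial_eG=\Cov(\s_x\s_y,\s_e)$. In duplicated variables put
\[
X_D(v)=1_{x,v\in D}\langle\s_x\s_v\rangle_D,\qquad Y_D(w)=1_{y,w\notin D}\langle\s_y\s_w\rangle_{D^c},
\]
where the brackets refer to zero-field models with doubled couplings. Only those $D$ that separate $x$ from $y$ and $v$ from $w$ contribute to $\partial_{vw}G$. Using the symmetry between $D$ and $D^c$, we get
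\begin{equation}\label{russo}
\partial_{vw}G=4\,\E_D\bigl[X_D(v)Y_D(w)+X_D(w)Y_D(v)\bigr].
\end{equation}

The edges between different cells form a graph whose components are cubes of diameter at most one. Let $vw$ be such an edge, and let $Q$ be the vertex set of its component. Since $|x-y|\ge2$, we may assume $x\notin Q$, exchanging $x$ and $y$ otherwise. Put $D'=D\setminus Q$. The Simon--Lieb and Griffiths inequalities give
\[
X_D(v)\le C\sum_{uu'}X_{D'}(u),\qquad Y_D(w)\le Y_{D'}(w)\le C\,Y_{D'}(u')\quad(u'\in Q),
\]
where the sum is over edges with $u\notin Q$ and $u'\in Q$. Each of these edges lies inside a cell. The map $D\mapsto D'$ has bounded multiplicity and changes probabilities by a bounded factor. So \eqref{russo} gives $\partial_{vw}G\le C\sum_{uu'}\partial_{uu'}G$, and therefore
\begin{equation}\label{allintra}
\sum_e\partial_eG\le C\sum_B\sum_{e\subset B}\partial_eG .
\end{equation}

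Changing the couplings in a single cell changes the law of $D$, and the functions $X_D$ and $Y_D$, by bounded factors. By \eqref{russo} the same is true of $\partial_eG$. Since the $\chi_B$ are independent, it follows that
\begin{equation}\label{resample}
\E\,\partial_eG\le Cp_1^{-1}\,\E[\chi_B\,\partial_eG]\qquad(e\subset B).
\end{equation}

For $s,t\ge0$ with $s+t\le\kappa$, let $\bar G(s,t)$ be the mean of $G$ when the couplings are $\beta-t-s\chi_B$ inside $B$ and $\beta-t$ between cells. By \eqref{allintra} and \eqref{resample}, $-\partial_t\bar G\le-K\partial_s\bar G$ for some $K=K(d,\ell,p_1)\ge1$. Hence $\bar G(\kappa-Kt,t)$ is non-decreasing in $t\in[0,\kappa/K]$, and $\bar G(\kappa,0)\le\bar G(0,\kappa/K)$.\hfill$\Box$

\end{document}
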